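\documentclass[twoside]{article}
\usepackage{amsmath}
\usepackage{theorem}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{
\theorembodyfont{\upshape}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\sect}{sect}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{An injectivity radius estimate for three-manifolds with nonnegative or almost nonnegative Ricci curvature}
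\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

To extract a smooth limit from a sequence of solutions of the Ricci flow, one needs a bound on curvature and a lower bound on the injectivity radius \cite{H2}. The first can usually be arranged by rescaling. For dilations of one closed solution at a finite time, the second comes from Perelman's noncollapsing theorem \cite{Pe}. His constant depends on the initial metric and the elapsed time, however. To study solutions as $t\rightarrow\infty$, or sequences of different manifolds, one wants an estimate that follows from the sign of the curvature alone.

The model is the theorem of Gromoll and Meyer \cite{GM}. A complete noncompact manifold with $0<\sect\leq1$ is diffeomorphic to Euclidean space, and its injectivity radius is at least $\pi$. Hamilton gave a version for sequences in \S25 of \cite{H1}, and Chow, Knopf and Lu \cite{CKL} supplied a complete proof. There one has bounds on the curvature and its derivatives, and assumes that:
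\begin{itemize}
\item the lower bounds of the curvature operators tend to zero;
\item the diameters tend to infinity;
\item the curvature operators at the origins are uniformly positive.
\end{itemize}
The conclusion is that the sequence does not collapse at the origins.

In dimension three the Ricci flow preserves the weaker condition $\Rc\geq0$, and the topological half of the Gromoll--Meyer theorem is known for it. By the work of Schoen and Yau \cite{SY} and Liu \cite{Li}, a complete noncompact $3$-manifold with $\Rc\geq0$ is diffeomorphic to $\R^{3}$ unless its universal cover splits off a line. The metric half is false for Ricci curvature in every dimension $n\geq4$. Croke and Karcher \cite{CK} asked which curvature conditions bound the volumes of unit balls from below. They constructed complete metrics with positive Ricci curvature and bounded sectional curvature, on $\R^{4}$ and in higher dimensions, for which these volumes tend to zero at infinity.

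To our knowledge, the three-dimensional case has been open, even with a bound that depends on the metric. The closest results need further hypotheses. Burago and Toponogov \cite{BT} bounded the injectivity radius of a closed simply connected $3$-manifold with $\sect\leq1$ in terms of a positive lower bound for $\Rc$. Dong \cite{D} obtained a bound on open $3$-manifolds with bounded curvature and uniformly positive scalar curvature. Reiris \cite{Re} ruled out collapse at infinity on $\R^{3}$ when $\Rc\geq0$ and the curvature decays quadratically. Lott \cite{Lo} ruled out long-time collapse for Ricci-pinched solutions of the Ricci flow.

In this paper we settle the three-dimensional case, with a universal constant. We then show that the estimate for sequences holds in dimension three with the Ricci tensor in place of the curvature operator, and with no bounds on derivatives of curvature.

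The arguments of \cite{GM,H1,CKL} rest on the second variation of a single geodesic, which Ricci curvature does not control. We follow \cite{SY} in using minimal surfaces instead. The main points of the proof are these.
\begin{itemize}
\item We prove a linear isoperimetric inequality (Proposition \ref{iso}). For any complete metric on $\R^{3}$ with $\Rc\geq0$, the area of an area-minimizing surface is at most a constant times its boundary length times its radius. No upper curvature bound or lower volume bound is assumed. The cone construction of Euclidean space is replaced by the heat flow on $1$-forms.
\item We show that a stable minimal disk cannot be long and thin when the curvature is bounded above (Lemma \ref{disk}).
\item The first estimate needs a surface that minimizes among all topological types, while the second needs a disk. We show by a parity argument that a minimizer spanning a suitable short loop contains a disk with short boundary (Proposition \ref{finddisk}).
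\end{itemize}

\section{The injectivity radius estimates}

All manifolds are smooth and connected. Our main result is:

\begin{theorem}
\label{main}There is a universal constant $c>0$ such that every complete metric on $\R^{3}$ with $\Rc\geq0$ and $\sect\leq1$ has injectivity radius at least $c$ at every point.
\end{theorem}

By \cite{Li}, this applies to every complete noncompact $3$-manifold with $\Rc\geq0$ and $\sect\leq1$ whose universal cover does not split. In particular it applies if $\Rc>0$ at one point.

\begin{definition}
\label{sequence}A sequence $\{\M_{i}^{3},g_{i},O_{i}\}$ of complete pointed $3$-manifolds with $\sect(g_{i})\leq1$ is a \textbf{sequence with almost nonnegative Ricci curvature} if:
\begin{enumerate}
\item $\Rc(g_{i})\geq-\delta_{i}$, where $\delta_{i}\searrow0$;
\item $\diam(\M_{i},g_{i})\rightarrow\infty$, infinite diameter being allowed; and
\item there is $\varepsilon>0$ such that $\Rc(g_{i})\geq\varepsilon$ on $B(O_{i},\varepsilon)$ for all $i$.
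\end{enumerate}
\end{definition}

\begin{theorem}
\label{seq}There is a universal constant $c>0$ such that for any sequence with almost nonnegative Ricci curvature and any $L<\infty$, one has
\[
\inj_{g_{i}}(x)\geq c\qquad\text{for all }x\in B(O_{i},L)
\]
when $i$ is sufficiently large.
\end{theorem}

Theorem \ref{main} also gives smooth long-time limits of the Ricci flow.

\begin{corollary}
\label{flow}Let $g(t)$, $0\leq t<\infty$, be a complete solution of the Ricci flow on $\R^{3}$ with $\Rc\geq0$ whose curvature is bounded on compact time intervals. Let $R$ be its scalar curvature.
\begin{enumerate}
\item If $tR\leq A$ for some $A\geq1$, then every $g(0)$-ball of radius $r>0$ has volume at least $cA^{-3}r^{3}$, where $c>0$ is universal.
\item If $tR$ is unbounded, then a sequence of dilations converges smoothly to a complete eternal solution whose universal cover is a nonflat steady gradient soliton.
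\end{enumerate}
\end{corollary}

The proof of Theorem \ref{main} has three steps:
\begin{description}
\item[(a)] span a very short loop by a compact area-minimizing surface, and show that the surface avoids a horoball;
\item[(b)] use the horoball to determine the shape of the surface near the loop, and cut out a disk with short boundary; and
\item[(c)] obtain incompatible upper and lower bounds for the area of this disk.
\end{description}

\begin{example}
Berger spheres with short fibers are simply connected, with $0<\sect\leq1$ after scaling by a bounded factor. So noncompactness is essential in Theorem \ref{main}. The product of a line with a very thin cigar shows that a curvature bound near the point in question is not enough. Round lens spaces show that assumption (2) of Definition \ref{sequence} is needed, and products of a paraboloid with short circles show the same for assumption (3).
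\end{example}

\begin{remark}
Our constants come from a compactness argument and are not explicit. We do not know whether Theorem \ref{main} holds with $c=\pi$.
\end{remark}

\section{Finding compact minimizers}

\begin{notation}
The letters $c$ and $C$ denote positive universal constants that may change from line to line. We write $V(p,r)$ for the volume of $B(p,r)$. For a surface $\Sigma$, we write $|\Sigma|$ for its area, $|\partial\Sigma|$ for its boundary length, $\nu$ for a unit normal, $\II$ for its second fundamental form, and $K$ for its Gauss curvature. We set $K_{-}=\max\{-K,0\}$. A \textbf{minimizer} is a smooth compact embedded oriented surface that has least mass among all compactly supported integral currents with the same boundary. A smooth compact subdomain of a minimizer is again a minimizer.
\end{notation}

A two-sided stable minimal surface $\Sigma$ in a $3$-manifold satisfies
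\begin{equation}
\int_{\Sigma}q\varphi^{2}\leq\int_{\Sigma}|\nabla\varphi|^{2},\qquad q\doteqdot\Rc(\nu,\nu)+|\II|^{2}, \label{stable}
\end{equation}
for all compactly supported Lipschitz $\varphi$ vanishing on $\partial\Sigma$. In an orthonormal tangent frame, the Gauss equation reads $2K=\Rc(e_{1},e_{1})+\Rc(e_{2},e_{2})-q$. So if $\Rc\geq-\delta$ with $\delta\geq0$, then $2K_{-}\leq q+2\delta$, and
\begin{equation}
2\int_{\Sigma}K_{-}\varphi^{2}\leq\int_{\Sigma}|\nabla\varphi|^{2}+2\delta\int_{\Sigma}\varphi^{2}. \label{Kminus}
\end{equation}
We also use Schoen's curvature estimate in the form proved in \cite{RST}. If $\Sigma$ is immersed in a complete $3$-manifold with $|\sect|\leq\kappa$, then
\begin{equation}
|\II|(y)\leq C\max\left\{d_{\Sigma}(y,\partial\Sigma)^{-1},\sqrt{\kappa}\right\}. \label{RST}
\end{equation}

In the rest of this section, $\M$ is $\R^{3}$ with a complete metric satisfying $\Rc\geq0$. Since we have no lower bound for its injectivity radius yet, we must show that a least-area surface does not run off to infinity in a cusp.

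\begin{lemma}
\label{exists}Every smooth embedded closed curve $\gamma\subset\M$ bounds a connected minimizer.
\end{lemma}

\begin{proof}
The compactness theorem of Federer and Fleming gives a current of least mass among the locally integral currents of finite mass with boundary $\gamma$. No nonzero cycle can be split off from it. By interior regularity and the boundary regularity theorem of Hardt and Simon \cite{HS}, it is therefore a connected, properly embedded, smooth oriented surface $D$ of multiplicity one with $\partial D=\gamma$. We must show that $D$ is compact.

Suppose it is not. Since $|D|<\infty$, inequality (\ref{Kminus}) with $\delta=0$ gives $\int_{D}K_{-}<\infty$. By Huber's theorem \cite{Hu}, an end of $D$ has the form $[0,\infty)\times(\R/2\pi\Z)$ with a metric $e^{2v}(dt^{2}+d\theta^{2})$. The function $\min\{t/T,1\}$ can be cut off at infinity with arbitrarily little extra energy. So (\ref{Kminus}) gives
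\[
\int_{\{t\geq T\}}K_{-}\leq\frac{\pi}{T}.
\]
Let $\bar{v}(t)$ be the mean of $v(t,\cdot)$. The boundary of $\{t\geq T\}$ has total geodesic curvature $-2\pi\bar{v}^{\prime}(T)$. Hence the Cohn-Vossen inequality for this half-cylinder says that
\[
2\pi\bar{v}^{\prime}(T)\geq\int_{\{t\geq T\}}K\geq-\frac{\pi}{T}.
\]
Thus $e^{2\bar{v}(t)}\geq e^{2\bar{v}(1)}/t$ for $t\geq1$. Jensen's inequality now gives $|D|\geq2\pi\int_{1}^{\infty}e^{2\bar{v}}\,dt=\infty$, which is a contradiction.
\end{proof}

\begin{lemma}
\label{barrier}Let $\sigma$ be a ray in $\M$, with Busemann function $b=\lim_{t\rightarrow\infty}\left(t-d(\cdot,\sigma(t))\right)$. If $D$ is a connected minimizer with nonempty boundary, then $\max_{D}b=\max_{\partial D}b$.
\end{lemma}

\begin{proof}
Suppose that $m\doteqdot\max_{D}b>\max_{\partial D}b$. Since $b$ is $1$-Lipschitz, the function $h=d(\cdot,D)-b+m$ is nonnegative. It vanishes along an asymptotic ray issuing from a maximum point of $b|_{D}$, and this ray leaves $D$ at once.

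If $z\notin D$ and $h(z)=0$, then $b=m$ at every point of $D$ nearest to $z$. So all points close to $z$ have their nearest points in the interior of $D$. As $D$ is minimal and $\Rc\geq0$, the function $d(\cdot,D)$ is superharmonic near $z$, while $b$ is subharmonic. By the strong maximum principle, $h$ vanishes near $z$.

The set $\M\setminus D$ is connected, because $D$ is connected and has boundary. Hence $h\equiv0$, and $b=m$ on $\partial D$. This is a contradiction.
\end{proof}

\section{Estimating the area of stable surfaces}

Here we test (\ref{Kminus}) with distance functions, a method that goes back to Pogorelov \cite{Po}; see also \cite{CM}.

\subsection{Stable disks are not thin}

\begin{lemma}
\label{disk}Let $P$ be a compact stable minimal disk with smooth boundary in a $3$-manifold with $\Rc\geq0$ and $\sect\leq\kappa$, where $\kappa>0$. Let $s$ be the intrinsic distance to $\partial P$, and let $S=\max s$. Then
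\[
|P|\geq\frac{1}{75}\,S\min\{S,\kappa^{-1/2}\}.
\]
\end{lemma}

\begin{proof}
Put $T=\frac{1}{2}\min\{S,\kappa^{-1/2}\}$. We estimate the area of $\{s\geq S-T\}$ from both sides.

Let $\theta$ be arc length on $\partial P$, and let $\rho(\theta)$ be the cut distance along the inward normal geodesic. In normal coordinates the area element is $J(\theta,u)\,du\,d\theta$ for $0\leq u<\rho(\theta)$, where $J>0$ and $J^{\prime\prime}=-KJ$. Define
\[
a(\theta)=\int_{0}^{\rho(\theta)}J\,du,\qquad k(\theta)=\int_{0}^{\rho(\theta)}u^{2}K_{-}J\,du.
\]
Then $\int a\,d\theta=|P|$. Taking $\varphi=s$ in (\ref{Kminus}) gives $\int k\,d\theta\leq|P|/2$. Since
\[
(u^{2}J^{\prime}-2uJ)^{\prime}=u^{2}J^{\prime\prime}-2J\leq u^{2}K_{-}J,
\]
we have $(J/u^{2})^{\prime}\leq k/u^{4}$. So for $S/4\leq u_{0}\leq S/2\leq u<\rho(\theta)$,
\[
J(u)\leq\frac{u^{2}}{u_{0}^{2}}J(u_{0})+\frac{ku^{2}}{3u_{0}^{3}}\leq16J(u_{0})+\frac{22k}{S}.
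\]
Averaging over $u_{0}$ gives $J(u)\leq(64a+22k)/S$. Therefore
\begin{equation}
|\{s\geq S-T\}|\leq75\,\frac{T}{S}\,|P|. \label{tip}
\end{equation}

Now choose $p$ with $s(p)=S$, and note that $K\leq\kappa$. If the injectivity radius of $P$ at $p$ is at least $T$, then the intrinsic ball of radius $T$ about $p$ has area at least $2T^{2}$, by G\"{u}nther's comparison theorem. Otherwise there is a simple geodesic loop at $p$ of length less than $2T$. It bounds a disk $P^{\prime}\subset P$. The Gauss--Bonnet formula gives $\int_{P^{\prime}}K\geq\pi$, so $|P^{\prime}|\geq\pi/\kappa\geq2T^{2}$. Every path from $P^{\prime}$ to $\partial P$ meets the loop, so $s\geq S-T$ on $P^{\prime}$.

In both cases the left side of (\ref{tip}) is at least $2T^{2}$, and the lemma follows.
\end{proof}

\subsection{Large stable surfaces avoid positive Ricci curvature}

The next lemma is a quantitative form of an argument in \cite{SY}. It is needed only for Theorem \ref{seq}.

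\begin{lemma}
\label{bump}For every $\varepsilon\in(0,1)$ there are $L<\infty$ and $\delta>0$ with the following property. Let $\M^{3}$ be complete, with $\sect\leq1$ and $\Rc\geq-\delta$, and let $\Rc\geq\varepsilon$ on $B(x,\varepsilon)$. Then no two-sided stable minimal immersion $\Sigma\rightarrow\M$ maps to $x$ a point $y$ whose intrinsic ball of radius $L+1$ is relatively compact in the interior of $\Sigma$.
\end{lemma}

\begin{proof}
Take $L\geq3$ and $\delta\leq1/(2L^{2})$, and suppose that $\Sigma$ and $y$ exist. Let $u$ be the intrinsic distance from $y$, and let $a(\rho)=|\{u<\rho\}|$. By (\ref{RST}), we have $|K|\leq C$ on $\{u\leq L\}$. Write the area element in polar coordinates as $J\,du\,d\theta$. For $t$ between $1$ and the cut distance,
\[
J(t)\leq J(1)+J^{\prime}(1)(t-1)+\int_{1}^{t}(t-u)K_{-}J\,du.
\]
Comparison gives $J^{\prime}(1)\leq CJ(1)$ and $J(1)\leq C\int_{0}^{1}J\,du$. We integrate in $t$ and $\theta$, and apply (\ref{Kminus}) with $\varphi=(\rho-u)_{+}$. For $1\leq\rho\leq L$ this yields
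\[
a(\rho)\leq Ca(1)\rho^{2}+\frac{1}{2}\int_{\Sigma}(\rho-u)_{+}^{2}K_{-}\leq Ca(1)\rho^{2}+\frac{1}{2}a(\rho).
\]
So $a(\rho)\leq Ca(1)\rho^{2}$. Now take $\varphi=\min\{1,(1-\log u/\log L)_{+}\}$ in (\ref{stable}) to get
\[
\varepsilon\,a(\varepsilon)\leq Ca(1)\left(\frac{1}{\log L}+\delta L^{2}\right).
\]
But $a(\varepsilon)\geq c\varepsilon^{2}a(1)$ by volume comparison. We reach a contradiction by choosing first $L$ large and then $\delta$ small.
\end{proof}

\section{The isoperimetric property}

In this section, $\M$ is again $\R^{3}$ with a complete metric satisfying $\Rc\geq0$.

\begin{proposition}
[Isoperimetric property]\label{iso}If $D\subset\bar{B}(p,r)\subset\M$ is a minimizer, then
\[
|D|\leq C\,r\,|\partial D|.
\]
\end{proposition}

We first bound the flux through $D$ of a divergence-free vector field. We then use duality to build a competitor for $D$.

Noncompactness enters through the Calabi--Yau volume bound in its relative form,
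\begin{equation}
V(p,\rho)\leq C\frac{\rho}{\rho^{\prime}}V(p,\rho^{\prime})\qquad\text{for }0<\rho\leq\rho^{\prime}. \label{CY}
\end{equation}
To see this, choose $z$ at distance $t>\rho$ from $p$. Then $B(p,\rho)$ lies in $B(z,t+\rho)\setminus B(z,t-\rho)$. By the Bishop--Gromov inequality, this annulus has volume at most $\frac{6\rho}{t+\rho}V(p,2t+\rho)$.

\begin{lemma}
\label{flux}Let $D\subset B(p,\rho)$ be a compact oriented surface. Let $\eta$ be a smooth coclosed $1$-form with compact support in $B(p,\rho)$ and $|\eta|\leq1$. Then for every $\lambda\geq1$,
\[
\left|\int_{D}\ast\eta\right|\leq\frac{C}{\lambda}|D|+C(1+\log\lambda)\,\rho\,|\partial D|.
\]
\end{lemma}

\begin{proof}
Let $\eta_{t}$ be the evolution of $\eta$ under the Hodge heat semigroup. Since $\M$ is complete, $\eta_{t}$ remains coclosed. We claim that on $B(p,\rho)$,
\begin{equation}
|\eta_{t}|+\sqrt{t}\,|d\eta_{t}|\leq Cm(t),\qquad m(t)\doteqdot\min\{1,\rho/\sqrt{t}\}. \label{heat}
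\end{equation}

Because $\Rc\geq0$, the norm $|\eta_{t}|$ is dominated by the scalar heat evolution of $|\eta|$; see \cite{HSU}. In particular $|\eta_{t}|\leq1$. The scalar heat kernel satisfies $H(y,z,t)\leq C/V(y,\sqrt{t})$ by \cite{LY}. Fix $x\in B(p,\rho)$. If $t\geq\rho^{2}$, then on $B(x,\sqrt{t})\times[t/2,t]$ the solution is bounded by $CV(p,\rho)/V(p,\sqrt{t})$. By (\ref{CY}), it is therefore bounded there by $Cm(t)$, for every $t>0$.

Bochner's formula gives $(\partial_{\tau}-\Delta)|\eta_{\tau}|^{2}\leq-2|\nabla\eta_{\tau}|^{2}$. Integrating this against the square of a cutoff function, we obtain
\[
\int_{3t/4}^{t}\int_{B(x,\sqrt{t}/2)}|\nabla\eta_{\tau}|^{2}\,d\tau\leq Cm(t)^{2}\,V(x,\sqrt{t}).
\]
In dimension three, $\ast d\eta_{\tau}$ is again a $1$-form that solves the Hodge heat equation. So $|d\eta_{\tau}|^{2}$ is a subsolution of the scalar heat equation. When $\Rc\geq0$, the value of a nonnegative subsolution at $(x,t)$ is at most $C$ times its mean over the parabolic cylinder above \cite{LT}. This proves (\ref{heat}).

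Since $\eta_{t}$ is coclosed, we have $\partial_{t}(\ast\eta_{t})=-d(\ast d\eta_{t})$. By Stokes' theorem,
\[
\int_{D}\ast\eta=\int_{D}\ast\eta_{T}+\int_{0}^{T}\int_{\partial D}\ast d\eta_{t}\,dt.
\]
Take $T=\lambda^{2}\rho^{2}$ and apply (\ref{heat}).
\end{proof}

\begin{notation}
We denote by $\mu$ the vector-valued measure $\nu\,\mathcal{H}^{2}|_{D}$, and by $\Vert\cdot\Vert$ the total mass of a measure. Thus $\Vert\mu\Vert=|D|$.
\end{notation}

The following fact is due to Federer \cite{Fe}. We include its short proof.

\begin{lemma}
\label{real}If $D$ is a minimizer, then $|D|\leq\Vert\mu-\nabla\psi\Vert$ for every compactly supported real function $\psi$ of bounded variation.
\end{lemma}

\begin{proof}
For almost every $s\in(0,1)$, the integer-valued function $\psi_{s}=\lfloor\psi+s\rfloor$ has compact support and bounded variation. So $\mu-\nabla\psi_{s}$ represents an integral current with boundary $\partial D$, and $|D|\leq\Vert\mu-\nabla\psi_{s}\Vert$.

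Away from $\partial D$, we can write $\mu=\nabla h$ locally, with $h$ integer-valued. There we have $\mu-\nabla\psi_{s}=-\nabla\lfloor\psi-h+s\rfloor$. None of these measures charges the curve $\partial D$. Hence the coarea formula gives $\int_{0}^{1}\Vert\mu-\nabla\psi_{s}\Vert\,ds=\Vert\mu-\nabla\psi\Vert$.
\end{proof}

\begin{proof}
[Proof of the isoperimetric property]Let $B=B(p,6r)$, and let $\lambda\geq1$ be a constant to be chosen. By Lemma \ref{flux} and the Hahn--Banach theorem, there is a vector-valued measure $X$ on $B$ with
\[
\Vert X\Vert\leq\frac{C}{\lambda}|D|+C(1+\log\lambda)\,r\,|\partial D|
\]
that agrees with $\mu$ on all smooth compactly supported divergence-free fields in $B$. By de Rham's theorem, $\mu-X=\nabla f$ for a distribution $f$ on $B$. As its gradient is a measure, $f$ is a function of locally bounded variation. Note that $\nabla f=-X$ outside $\bar{B}(p,r)$. It remains to cut $f$ off.

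Let $E_{0},\dots,E_{N}$ be those components of $\M\setminus\bar{B}(p,3r)$ that are not contained in $B(p,4r)$. Each contains a ball of radius $r$ centered at distance $4r$ from $p$, so $N\leq C$. Since $\R^{3}$ has one end, exactly one of them is unbounded, say $E_{0}$. The closed sets $\bar{E}_{j}$ and $\M\setminus E_{j}$ are connected, and they cover the simply connected manifold $\M$. Hence their intersection $\partial E_{j}$ is connected.

Choose a maximal $r/2$-separated set $\{y_{\alpha}\}$ in $\partial E_{j}$. It has at most $C$ elements. The balls $B_{\alpha}=B(y_{\alpha},3r/2)$ cover $E_{j}\cap B(p,4r)$, lie in $B(p,5r)\setminus\bar{B}(p,r)$, and have comparable volumes. Let $f_{\alpha}$ be the mean of $f$ on $B_{\alpha}$. Buser's Poincar\'{e} inequality \cite{Bu} gives
\[
\int_{B_{\alpha}}|f-f_{\alpha}|\leq Cr\,|\nabla f|(B_{\alpha})\leq Cr\Vert X\Vert.
\]
Since $\partial E_{j}$ is connected, any two of the $y_{\alpha}$ are joined by a chain of them with steps shorter than $r$. Consecutive balls in such a chain share a ball of radius $r/2$. So there is a constant $a_{j}$ with
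\begin{equation}
\int_{E_{j}\cap B(p,4r)}|f-a_{j}|\leq Cr\Vert X\Vert. \label{poincare}
\end{equation}
After subtracting a constant from $f$, we may assume that $a_{0}=0$.

Let $\zeta_{j}$ equal $\min\{d(p,\cdot)/r-3,1\}$ on $E_{j}$ and zero elsewhere. Put $\zeta=\sum_{j}\zeta_{j}$ and
\[
\psi=(1-\zeta)f+\sum_{j}a_{j}\zeta_{j}.
\]
The function $1-\zeta$ is supported in $\bar{B}(p,4r)$, and $a_{0}=0$. So $\psi$ is a compactly supported function of bounded variation on $\M$. Since $\zeta=0$ near $D$, we have
\[
\mu-\nabla\psi=(1-\zeta)X+\sum_{j}(f-a_{j})\nabla\zeta_{j}.
\]
Lemma \ref{real} and (\ref{poincare}) now give
\[
|D|\leq C\Vert X\Vert\leq\frac{C_{0}}{\lambda}|D|+C_{0}(1+\log\lambda)\,r\,|\partial D|,
\]
where $C_{0}\geq1$ is universal. Choosing $\lambda=2C_{0}$ completes the proof.
\end{proof}

\section{Finding a disk with short boundary\label{finding}}

Throughout this section we suppose that Theorem \ref{main} is false. After rescaling, we obtain complete manifolds $(\M_{i},g_{i})$ diffeomorphic to $\R^{3}$ and points $x_{i}\in\M_{i}$ with
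\[
\Rc(g_{i})\geq0,\qquad\sect(g_{i})\leq\kappa_{i}\searrow0,\qquad\inj_{g_{i}}(x_{i})=1.
\]
The first two conditions imply $|\sect(g_{i})|\leq\kappa_{i}$. By the Cheeger--Gromov compactness theorem, a subsequence converges in the pointed $C^{1,\alpha}$ topology to a complete, noncompact, orientable flat manifold $(\N,x)$. The geodesic loops of length $2$ at $x_{i}$ subconverge to a geodesic loop, so $\N$ is not simply connected. We use the convergence to regard any compact subset of $\N$ as a subset of $\M_{i}$ for large $i$.

\subsection{Identifying the limit}

Choose rays $\sigma_{i}$ from $x_{i}$. We may assume that they converge to a ray $\sigma$ in $\N$. Let $b_{i}$ and $b$ be the corresponding Busemann functions.

\begin{lemma}
\label{avoid}Let $\gamma\subset\N$ be a smooth embedded closed curve, and let $D_{i}\subset\M_{i}$ be connected minimizers bounded by $\gamma$. If $Z\subset\N$ is compact and $\min_{Z}b>\max_{\gamma}d(x,\cdot)$, then $D_{i}\cap Z=\emptyset$ for large $i$.
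\end{lemma}

\begin{proof}
By Lemma \ref{barrier}, we have $b_{i}\leq\max_{\gamma}d(x,\cdot)+o(1)$ on $D_{i}$. For fixed $t$, we have $b_{i}\geq t-d(\cdot,\sigma(t))-o(1)$ on $Z$. Finally, $t-d(\cdot,\sigma(t))\rightarrow b$ uniformly on $Z$ as $t\rightarrow\infty$.
\end{proof}

\begin{lemma}
\label{model}After scaling by a constant, $\N$ is the quotient of $\mathbb{C}\times\R$ by the group generated by $(z,h)\mapsto(z,h+1)$ or by $(z,h)\mapsto(-z,h+1)$.
\end{lemma}

\begin{proof}
The manifold $\N$ is a flat vector bundle over a circle, a torus or a Klein bottle. The last case is impossible, because a Klein bottle does not embed in $\R^{3}$.

Suppose that $\N=\mathcal{T}^{2}\times\R$. Then $b$ is a height function. Choose simple closed curves $\gamma,\gamma^{\prime}$ in the torus through $x$ with intersection number one, and let $Z$ be a parallel torus on which $b$ is large. By Lemmas \ref{exists} and \ref{avoid}, both curves bound in $\M_{i}\setminus Z$. So each has linking number zero with the parallel copy of the other in $Z$. Equivalently, $\gamma$ has linking number zero with both normal push-offs of $\gamma^{\prime}$. But these two linking numbers differ by the intersection number. This is a contradiction.

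So after scaling, $\N$ is the quotient of $\mathbb{C}\times\R$ by a screw motion $(z,h)\mapsto(\omega z,h+1)$ with $|\omega|=1$. Since $d(x,\cdot)-|z|$ is bounded, the ray $\sigma$ lifts to a horizontal half-line, with some unit direction $v\in\mathbb{C}$. Comparison with the Euclidean Busemann functions of all the lifts of $\sigma$ shows that
\[
b(z,h)\geq\sup_{j\in\Z}\langle z,\omega^{j}v\rangle-\operatorname{const}.
\]
If $\omega\neq\pm1$, the supremum is at least $|z|/2$. Then Lemma \ref{avoid} applies to the core circle $\{z=0\}$ and a large torus $Z=\{|z|=\operatorname{const}\}$. It shows that the core circle bounds inside a solid torus, which is absurd.
\end{proof}

\begin{notation}
We scale the $g_{i}$ by the same constant, and continue to write $\kappa_{i}\rightarrow0$ for their curvature bounds. Let $r=|z|$, let $\gamma=\{r=0\}$, and let $D_{i}\subset\M_{i}$ be a connected minimizer bounded by $\gamma$. Put $m=1$ in the first case of Lemma \ref{model} and $m=2$ in the second. Then $\tau(z,h)=(z,h+m)$ is a deck transformation. The lines parallel to the axis project to \textbf{vertical circles} in $\N\setminus\gamma$, which have length $m$ and homology class $m[\gamma]$.

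Choose $\Lambda_{i}\rightarrow\infty$ so slowly that the solid torus $\{r\leq4\Lambda_{i}\}$ is identified with a subset of $\M_{i}$, and the $C^{1}$ distance there between $g_{i}$ and the flat metric tends to zero.
\end{notation}

Since $b$ is unbounded above, Lemma \ref{avoid} gives a fixed vertical circle that misses $D_{i}$ for large $i$. The vertical circles in $\{0<r\leq4\Lambda_{i}\}$ are all homotopic in the complement of $\gamma=\partial D_{i}$. Hence
\begin{equation}
\text{each of them has algebraic intersection number zero with }D_{i}. \label{unlinked}
\end{equation}

\subsection{Finding tubes}

\begin{lemma}
\label{tubes}For large $i$, every $y\in D_{i}$ with $\Lambda_{i}\leq r(y)\leq2\Lambda_{i}$ lies on the central circle $\beta_{y}$ of an embedded annulus $A_{y}\subset D_{i}$ with the following property: $A_{y}$ is a normal graph over a totally geodesic cylinder $[-200,200]\times(\R/m\Z)\subset\N$ ruled by vertical circles. The $C^{2}$ norm of the graph tends to zero as $i\rightarrow\infty$, uniformly in $y$.
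\end{lemma}

\begin{proof}
Lift a neighborhood of $y$ to $\mathbb{C}\times\R$. Let $\tilde{y}$ be a lift of $y$, and let $\Pi$ be the tangent plane at $\tilde{y}$ of the lifted surface $\tilde{D}$. We measure height in a direction normal to $\Pi$. By (\ref{RST}) and the $C^{1}$ convergence of the metrics, the Euclidean second fundamental form of $\tilde{D}$ tends to zero uniformly on $B(\tilde{y},\Lambda_{i}/2)$.

So for large $i$, each point of $\tilde{D}\cap B(\tilde{y},100)$ lies on a \emph{sheet} of $\tilde{D}$, by which we mean a graph over the disk of radius $1000$ about $\tilde{y}$ in $\Pi$ whose gradient and Hessian are $o(1)$. Indeed, if the tangent plane at such a point made a definite angle with $\Pi$, then $\tilde{D}$ would intersect itself. There are finitely many sheets, and they are ordered by height. Let $\Sigma_{j}$ be the sheet through $\tau^{j}\tilde{y}$, for $|j|\leq40$. It agrees with $\tau^{j}\Sigma_{0}$ over their common domain.

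We claim that $\Sigma_{1}=\Sigma_{0}$. If not, we may assume that $\Sigma_{1}$ lies above $\Sigma_{0}$. Then each $\Sigma_{j+1}$ lies above $\Sigma_{j}$. Start at a point $w$ just above $\tilde{y}$, travel just above $\Sigma_{0}$ until directly below $\tau w$, and then ascend to $\tau w$. This path crosses once each sheet that lies above $\Sigma_{0}$ and not above $\Sigma_{1}$, and it crosses no others. It projects to a loop homotopic in $\{0<r\leq4\Lambda_{i}\}$ to a vertical circle. So by (\ref{unlinked}), two consecutive sheets among those crossed have opposite orientations.

Let $W$ be the open region between these two sheets over the disk of radius $10$ about $\tilde{y}$. Its height is less than $3$. It lies between $\Sigma_{0}$ and $\Sigma_{1}$, so it is disjoint from $\tau^{j}W$ for $0<|j|<40$. All other nontrivial deck transformations move points of $W$ by more than its diameter. Hence $W$ embeds in $\M_{i}$. Adding $\partial W$ to $D_{i}$ with the appropriate sign removes two disks of total area $200\pi+o(1)$, and inserts an annulus of area at most $60\pi+o(1)$. This contradicts the minimality of $D_{i}$, and proves the claim.

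Thus $\Sigma_{0}$ contains $\tau\tilde{y}$, so $\Pi$ makes an angle $o(1)$ with a vertical plane. Written as a graph over that plane, $\Sigma_{0}$ is periodic under $\tau$. Its projection contains the required annulus.
\end{proof}

\subsection{Cutting along the tubes}

\begin{proposition}
\label{finddisk}For large $i$, the surface $D_{i}$ contains a smooth closed disk $P_{i}$ with
\[
|\partial P_{i}|\leq3\qquad\text{and}\qquad\int_{P_{i}}K\geq\pi.
\]
\end{proposition}

\begin{proof}
Choose a maximal subset $\{y_{j}\}$ of $D_{i}\cap\{\Lambda_{i}\leq r\leq2\Lambda_{i}\}$ whose points are at intrinsic distance at least $40$ from one another. By Lemma \ref{tubes}, the circles $\beta_{y_{j}}$ have length $m+o(1)$ and geodesic curvature $o(1)$. Their two-sided collars of width $10$ are pairwise disjoint, and $K=o(1)$ on these collars.

Cut $D_{i}$ along all the $\beta_{y_{j}}$. For each resulting piece $Q$, let $k(Q)$ be the number of its boundary circles other than $\gamma$. Each cut creates two boundary circles, so $\sum_{Q}k(Q)$ is even. Let $Q_{0}$ be the piece that contains $\gamma$.

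We first show that $k(Q_{0})$ is odd. Let $y\in D_{i}$ satisfy $r(y)=3\Lambda_{i}/2$. Consider the two points obtained by moving a distance $50$ from $y$ along $A_{y}$ in either direction. By maximality, each is within intrinsic distance $40$ of some $y_{j}$. The corresponding circles $\beta_{y_{j}}$ lie in $A_{y}$, on opposite sides of $\beta_{y}$. They are essential in $A_{y}$, because they are not null-homologous in $\N$. So $y$ lies in an annulus bounded by two of the cuts, and $y\notin Q_{0}$.

It follows that $Q_{0}$ lies in the solid torus $\{r<3\Lambda_{i}/2\}$. In the homology of this solid torus, the generator $[\gamma]$ is therefore a sum of $k(Q_{0})$ terms $\pm m[\gamma]$. Hence $m=1$ and $k(Q_{0})$ is odd.

Now let $Q$ be any other piece. Let $G$ be its genus, and let $k=k(Q)$. Then $k\geq1$, since $D_{i}$ is connected. Apply (\ref{Kminus}) on $Q$ to a function that increases linearly from $0$ to $1$ across each of the $k$ collars and equals $1$ elsewhere. Its energy is $k(1+o(1))/10$. The integral of $|K|$ over the collars and the total geodesic curvature of $\partial Q$ are both $k\cdot o(1)$. So for large $i$, the Gauss--Bonnet formula gives
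\[
2\pi(2-2G-k)\geq-\frac{k}{5}.
\]
This forces $G=0$ and $k\in\{1,2\}$. That is, $Q$ is a disk or an annulus.

By parity, at least one piece is a disk $P_{i}$. Its boundary has length $1+o(1)$, and $\int_{P_{i}}K=2\pi+o(1)$.
\end{proof}

\section{Proof of the injectivity radius estimates}

\begin{proof}
[Proof of Theorem \ref{main}]If the theorem is false, then \S\ref{finding} provides the disks $P_{i}\subset\M_{i}$ of Proposition \ref{finddisk}. Each $P_{i}$ is a minimizer. Let $S_{i}$ be the largest intrinsic distance from a point of $P_{i}$ to $\partial P_{i}$. Then $P_{i}$ lies in a ball of radius $S_{i}+2$, so the isoperimetric property gives
\[
|P_{i}|\leq C(S_{i}+2).
\]
Since $K\leq\kappa_{i}$ and $\int_{P_{i}}K\geq\pi$, we have $|P_{i}|\rightarrow\infty$. Hence $S_{i}\rightarrow\infty$, and $|P_{i}|/S_{i}$ is bounded. But Lemma \ref{disk} gives
\[
\frac{|P_{i}|}{S_{i}}\geq\frac{1}{75}\min\{S_{i},\kappa_{i}^{-1/2}\}\rightarrow\infty.
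\]
This contradiction proves the theorem.
\end{proof}

For sequences we need the structure of collapse with bounded curvature on regions of bounded diameter. The following is the three-dimensional case of results of Fukaya \cite{Fu} and Cheeger, Fukaya and Gromov \cite{CFG}, according to which such a region carries a pure nilpotent structure with small orbits of positive dimension.

\begin{lemma}
\label{collapse}Let $(\M_{i}^{3},O_{i})$ be complete and oriented, with uniformly bounded curvature, $\diam\M_{i}\rightarrow\infty$ and $\inj(O_{i})\rightarrow0$. Fix $\rho<\infty$. Then along a subsequence there are compact connected submanifolds $U_{i}\supset B(O_{i},\rho)$ with nonempty boundary such that either:
\begin{enumerate}
\item $U_{i}$ is Seifert fibered, and the lengths of the fibers tend to zero; or
\item $U_{i}$ is $\mathcal{T}^{2}\times[0,1]$, a solid torus, or the orientable interval bundle over the Klein bottle. It is the union of tori parallel to the boundary and, in the last two cases, a core. The intrinsic diameters of these leaves tend to zero.
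\end{enumerate}
\end{lemma}

In the first case, a finite cover of $U_{i}$ is the product of a surface with the fiber. In the second, a finite cover is $\mathcal{T}^{2}\times[0,1]$ or a solid torus, and short loops in the leaf through $O_{i}$ generate a subgroup of finite index in $\pi_{1}(U_{i})$. So in both cases there are a finite cover $\hat{U}_{i}$ and a closed curve $\beta_{i}\subset\hat{U}_{i}$ such that $\beta_{i}$ is nonzero in $H_{1}(\hat{U}_{i};\mathbb{Q})$ and projects into a ball of radius $o(1)$ about $O_{i}$.

\bigskip

\begin{proof}
[Proof of Theorem \ref{seq}]We may assume that $\delta_{i},\varepsilon<1$, so that $|\sect(g_{i})|\leq2$. Let $x_{i}\in B(O_{i},L)$. By \cite{CGT}, it is enough to show that every subsequence has a further subsequence along which $V(x_{i},1)$ is at least a universal positive constant.

We first smooth the metrics. By Shi's theorem \cite{Sh}, the Ricci flow starting from $g_{i}$ exists up to a universal time $t_{0}>0$. Its curvature is universally bounded, its metrics are universally equivalent to $g_{i}$, and all derivatives of curvature are universally bounded at time $t_{0}$.

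Let $\lambda_{1}\leq\lambda_{2}\leq\lambda_{3}$ be the eigenvalues of $\Rc$. In the barrier sense,
\[
(\partial_{t}-\Delta)\lambda_{1}\geq\lambda_{1}(\lambda_{2}+\lambda_{3})+(\lambda_{2}-\lambda_{3})^{2}\geq-C|\lambda_{1}|.
\]
By the maximum principle, $u=\lambda_{1}+\delta_{i}e^{Ct}$ is nonnegative. It satisfies $(\partial_{t}-\Delta)u\geq-Cu$. For $A=A(\varepsilon)$ large, the Laplacian comparison theorem shows that
\[
\varepsilon e^{-At}\left(1-\varepsilon^{-2}d_{t}(O_{i},\cdot)^{2}\right)_{+}^{2}
\]
is a subsolution of this inequality. Hence $u(O_{i},t_{0})\geq\varepsilon e^{-At_{0}}$.

So after scaling by a universal factor and discarding finitely many terms, the metrics at time $t_{0}$ again satisfy Definition \ref{sequence}, with new $\delta_{i}$ and $\varepsilon$. It suffices to bound their volumes. We may therefore assume that all derivatives of the curvature of $g_{i}$ are bounded uniformly in $i$.

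We next show that $\inj(O_{i})$ has some positive lower bound. Suppose instead that it tends to zero along a subsequence. We may pass to orientable double covers, since this at most doubles the volumes of unit balls. Let $L_{0}$ be the constant $L$ given by Lemma \ref{bump} for $\varepsilon/2$. Apply Lemma \ref{collapse} with $\rho=L_{0}+4$ to obtain $\hat{U}_{i}$ and $\beta_{i}$.

Give the double of $\hat{U}_{i}$ a smooth metric that agrees, in the first copy, with the lift of $g_{i}$ over $B(O_{i},L_{0}+3)$. The double retracts onto $\hat{U}_{i}$, so $\beta_{i}$ is nonzero in its rational homology. Minimize area in an integral homology class that has nonzero intersection number with $\beta_{i}$. This gives a closed, two-sided, stable minimal surface that meets $\beta_{i}$ at some point $y$. For large $i$, the intrinsic ball of radius $L_{0}+2$ about $y$ projects to a stable minimal immersion into $\M_{i}$, and $y$ projects into $B(O_{i},\varepsilon/2)$. Since $\delta_{i}\rightarrow0$, this contradicts Lemma \ref{bump}.

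Hence a subsequence of $(\M_{i},g_{i},O_{i})$ converges smoothly to a complete noncompact manifold with $\sect\leq1$ and $\Rc\geq0$, whose Ricci curvature is positive at the origin. By \cite{Li}, the limit is diffeomorphic to $\R^{3}$. By Theorem \ref{main}, its unit balls have volume at least a universal constant $c>0$. The points $x_{i}$ stay at bounded distance from $O_{i}$, so $V(x_{i},1)\geq c/2$ for large $i$.
\end{proof}

\begin{proof}
[Proof of Corollary \ref{flow}]Since $\Rc\geq0$, we have $|\sect|\leq R/2$. So Theorem \ref{main} gives
\begin{equation}
\inj(g(t))\geq c\left(\sup R(\cdot,t)\right)^{-1/2}\qquad\text{for all }t\geq0. \label{injflow}
\end{equation}

Suppose that $tR\leq A$. By (\ref{injflow}), the $g(t)$-ball of radius $\sqrt{t/A}$ about any point $p$ has volume at least $c(t/A)^{3/2}$. The distance estimate in \S17 of \cite{H1} gives $d_{0}\leq d_{t}+C\sqrt{At}$, so this ball lies in the $g(0)$-ball of radius $r=C\sqrt{At}$ about $p$. The volume form is nonincreasing in time. Hence the latter ball has $g(0)$-volume at least $c(t/A)^{3/2}\geq cA^{-3}r^{3}$. Since $t>0$ is arbitrary, this proves the first assertion.

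Suppose that $tR$ is unbounded. Choose points and times as for Type IIb solutions in \S16 of \cite{H1}. The corresponding dilations have $R=1$ at their origins, and $R\leq1+o(1)$ on every compact time interval. By (\ref{injflow}) and \cite{H2}, a subsequence converges smoothly to a complete eternal solution on which $R$ attains its maximum value $1$. Its curvature operator is nonnegative by the Hamilton--Ivey estimate (\S24 of \cite{H1}). Its universal cover either has positive curvature operator or is the product of a line with a positively curved surface. In both cases, the cover is a steady gradient soliton by Hamilton's theorem on eternal solutions \cite{H3}.
\end{proof}

\end{document}
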